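\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Pc}{{\cal P}_X}
\newcommand{\Nc}{{\cal N}_X}
\newcommand{\Bc}{{\cal B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\begin{document}

\begin{center}
{\Large\bf Rational Curves and the Canonical Bundle of Compact Pluriclosed Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We prove Mori's Cone Theorem, with the optimal length bound $n+1$, on every compact complex $n$-dimensional manifold that carries a pluriclosed metric. In particular, such a manifold contains a rational curve as soon as its canonical bundle is negative on some curve. We deduce this from a second result: after the addition of an arbitrarily small positive forcing term, the pluriclosed flow exists up to the cohomological time predicted by Streets and Tian.}

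\section{Introduction}\label{section:Introduction}

Let $X$ be a compact connected complex manifold with $\dim_\C X=n\geq 2$. In [MP21a] and [MP21b], Marouani and Popovici asked how much positivity the canonical bundle $K_X$ inherits from hyperbolicity when $X$ is not K\"ahler. They introduced {\it balanced hyperbolic} manifolds for this purpose and studied them through dual cones in the Bott-Chern and Aeppli cohomologies.

The projective model for their question has two parts. One is Kobayashi's conjecture that $K_X$ is ample when $X$ has no {\it entire} curves. It was recently proved in [OAI26] for K\"ahler manifolds and in [QT26], [LSWZ26] in general. The other is Mori's Cone Theorem [Mor82], by which {\it rational} curves account for all the negativity of $K_X$. Its K\"ahler version results from [HoP16], [CH20], [HaP24] and [Ou25]. This second part is false on general compact complex manifolds, and even on balanced hyperbolic ones (see $\S.$\ref{subsection:example}).

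We show that it holds whenever $X$ has a {\bf pluriclosed} (or SKT) metric, namely a Hermitian metric $\omega$ with $\partial\bar\partial\omega=0$. We then call $X$ a {\it pluriclosed manifold}. This class contains all compact complex surfaces and all compact K\"ahler and generalised K\"ahler manifolds. It is stable under products, blow-ups and passage to submanifolds.

\vspace{2ex}

{\bf (I) The Cone Theorem}

\vspace{1ex}

Let $\Pc\subset H^{1,\,1}_A(X,\,\R)$ be the open convex cone of Aeppli classes of pluriclosed metrics. Let $\Nc\subset H^{n-1,\,n-1}_{BC}(X,\,\R)$ be the cone of Bott-Chern classes of $d$-closed positive currents of bidimension $(1,\,1)$. It contains the classes of all the curves of $X$. We also write $K_X$ for the Aeppli class of $-c_1(X)$.

\begin{The}\label{The:cone} Let $X$ be a compact {\bf pluriclosed} manifold with $\dim_\C X=n$.

\vspace{1ex}

(i)\, There is an at most countable family of {\bf rational curves} $C_j\subset X$ with $0<-K_X\cdot C_j\leq n+1$ such that
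$$\Nc=\Nc\cap\{K_X\geq 0\}+\sum_j\R_{\geq 0}\,[C_j].$$
For every $\alpha\in\Pc$, only finitely many of them satisfy $(K_X+\alpha)\cdot C_j<0$.

\vspace{1ex}

(ii)\, For every $\alpha\in\Pc$, we have
$$\mu(\alpha):=\sup\{t\geq 0\,\mid\,\alpha+tK_X\in\Pc\}=\inf_j\frac{\alpha\cdot C_j}{-K_X\cdot C_j},$$
and the infimum is attained unless the family is empty.
\end{The}

\begin{Cor}\label{Cor:Mori} If a compact pluriclosed manifold $X$ has {\bf no rational curves}, for instance if it is aspherical, then $K_X\in\overline{\Pc}$. In particular, $K_X\cdot C\geq 0$ for every curve $C\subset X$.
\end{Cor}

The bound $n+1$ is reached by $\Proj^n$. Aeppli cohomology cannot be replaced by Bott-Chern cohomology in Corollary \ref{Cor:Mori}: the standard Hopf surface has no rational curves, yet its canonical bundle is not pseudo-effective.

\vspace{2ex}

{\bf (II) The pluriclosed flow}

\vspace{1ex}

Let $\rho(\omega)$ be the $(1,\,1)$-part of the Bismut-Ricci form of a pluriclosed metric $\omega$. Streets and Tian introduced the flow $\partial_t\omega_t=-\rho(\omega_t)$ in [ST10]. They conjectured in [ST13, Conjecture 5.2] that it stays smooth for as long as its Aeppli class stays in $\Pc$, as the K\"ahler-Ricci flow does in the K\"ahler cone [TZ06]. This has been established on several special backgrounds (see e.g. [Str16], [GJS23], [FSV26]) and recently on K\"ahler manifolds [Str26]. We prove it on every pluriclosed manifold for the flow
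\begin{equation}\label{eqn:flow}\partial_t\omega_t=-\rho(\omega_t)+\chi,\end{equation}
where $\chi$ is any fixed pluriclosed metric, however small. Put
$$m(\omega):=\inf\bigg\{\int_C\omega\,\bigg|\,C\subset X\mbox{ is a rational curve}\bigg\}\in(0,\,+\infty].$$

\begin{The}\label{The:flow} Let $\omega_0$ and $\chi$ be pluriclosed metrics on a compact complex manifold $X$ with $\dim_\C X=n$. Let $[0,\,T)$ be the maximal existence interval of the solution of (\ref{eqn:flow}) starting at $\omega_0$. Then:

\vspace{1ex}

(i)\, $T\geq m(\omega_0)/(2\pi(n+1))$;

\vspace{1ex}

(ii)\, $T=\sup\{t\geq 0\,\mid\,[\omega_0]_A+t\,[\chi]_A+2\pi t\,K_X\in\Pc\}$;

\vspace{1ex}

(iii)\, if $T<+\infty$, there is a {\bf rational curve} $C$ with $0<-K_X\cdot C\leq n+1$ whose $\omega_t$-area tends to $0$ as $t\to T$.
\end{The}

The positivity of $\chi$ is essential in $\S.$\ref{section:lower-bound}, and we do not settle the original conjecture, where $\chi=0$. However, Theorem \ref{The:cone} computes the existence time that it predicts.

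\vspace{2ex}

The proof rests on an exact identity (Proposition \ref{Prop:second-variation}). It says that, along the flow, the area of a holomorphic disc solves a {\it heat equation on the space of discs}. A maximum principle on that space bounds the derivatives of discs of small area ($\S.$\ref{section:discs}). A blow-up argument then turns this into a pointwise lower bound for $\omega_t$ ($\S.$\ref{section:lower-bound}). In the K\"ahler case, that last step would be carried out with a global potential, which we do not have.

The idea of controlling $K_X$ through the second variation of extremal holomorphic discs is due to [OAI26]. See [Iwa26] for an exposition and [LSWZ26] for the use of disc functionals in the study of rational curves. We claim no novelty for the K\"ahler case of Proposition \ref{Prop:second-variation}, although we use no result of those papers. The count leading to $n+1$ is the one in Mori's bend-and-break.

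\section{Background}\label{section:background}

\subsection{The cones}

We use the duality between $H^{1,\,1}_A(X,\,\R)$ and $H^{n-1,\,n-1}_{BC}(X,\,\R)$ (see [Sch07]). The two arguments below are known, cf. [HL83] and [Ver14] respectively.

\begin{Lem}\label{Lem:cones} Let $\omega$ be a pluriclosed metric on $X$.

(i)\, The cone $\Nc$ is closed, with compact base $\Nc\cap\{[\omega]_A=1\}$. A class lies in $\Pc$ if and only if it is positive on $\Nc\setminus\{0\}$.

(ii)\, For every $M$, the curves of $\omega$-area at most $M$ have only finitely many classes in $\Nc$. In particular, $m(\omega)$ is attained when it is finite.
\end{Lem}

\noindent{\it Proof.} (i)\, The $d$-closed positive currents $S$ with $\int_XS\wedge\omega=1$ form a weakly compact set, whence the first claim. Suppose that a class $\alpha$ contains no metric. The Hahn-Banach Theorem separates the affine space of its representatives from the open cone of positive forms. This gives a positive current $S\neq 0$ that kills the Aeppli-exact forms, hence is $d$-closed, and satisfies $\alpha\cdot[S]\leq 0$. Its class is non-zero since $[\omega]_A\cdot[S]>0$. The converse is clear.

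(ii)\, The function $Z\mapsto\int_Z\omega$ on the Barlet space of effective $1$-cycles is continuous and has compact sublevel sets (see [BM14]). It is harmonic on every holomorphic disc of cycles, since proper direct images commute with $\partial\bar\partial$. On each connected component it attains a minimum, so it is constant there. This holds for all pluriclosed metrics, and their classes span $H^{1,\,1}_A(X,\,\R)$. Thus $[Z]$ is constant on each component. Finally, a compact set meets only finitely many components. \hfill $\Box$

\subsection{The flow}

For $\omega=ig_{j\bar k}\,dz^j\wedge d\bar z^k$, we put
$$\Delta:=g^{j\bar k}\partial_j\partial_{\bar k},\qquad T_{jk\bar l}:=\partial_jg_{k\bar l}-\partial_kg_{j\bar l},\qquad \tau:=g^{k\bar l}T_{jk\bar l}\,dz^j,$$
and $\Ric(\omega):=-i\partial\bar\partial\log\det g$. For a $(1,\,0)$-form $\eta$, let $D\eta:=i\partial\bar\eta-i\bar\partial\eta$. Then
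\begin{equation}\label{eqn:rho}\rho(\omega)=\Ric(\omega)+D\tau.\end{equation}
This form represents $-2\pi K_X$ in Aeppli cohomology and is unchanged when $\omega$ is rescaled. If $\omega$ is pluriclosed, it has the expression (see [ST10], [Str16, \S 2]):
\begin{equation}\label{eqn:rho-coordinates}-\rho(\omega)_{j\bar k}=\Delta g_{j\bar k}-g^{p\bar q}g^{l\bar m}\,\partial_pg_{j\bar m}\,\partial_{\bar q}g_{l\bar k}+Q_{j\bar k},\end{equation}
where $Q_{j\bar k}:=g^{p\bar q}g^{l\bar m}T_{jp\bar m}\overline{T_{kq\bar l}}\geq 0$. Thus (\ref{eqn:flow}) is strictly parabolic. It has a unique maximal solution by pluriclosed metrics, as in [ST10], since $\chi$ is a fixed $\partial\bar\partial$-closed term. Throughout, we put
$$v:=\tr_{\omega_t}\chi,\qquad w:=\log v.$$

\begin{Lem}\label{Lem:Schwarz} (i)\, We have $(\partial_t-\Delta)w\leq C_1v$, where $C_1>0$ depends only on $\chi$.

(ii)\, If $T<+\infty$, then $v$ is unbounded on $X\times[0,\,T)$.
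\end{Lem}

For the unforced flow, both statements are in [Str16]. We check (ii) in the Appendix.

\vspace{1ex}

\noindent{\it Proof of (i).} The first two terms in (\ref{eqn:rho-coordinates}) form minus the mean Chern curvature of $(T^{1,\,0}X,\,\omega_t)$, so they can be computed in any holomorphic frame. At a given point, take a frame that is normal for $\chi$ and in which $g=\operatorname{diag}(\lambda_j)$, together with $\omega_t$-orthonormal coordinates. As $Q+\chi\geq 0$, we get
$$(\partial_t-\Delta)v\leq-N+C_1v^2,\qquad N:=\sum_{p,j,k}\frac{|\partial_pg_{j\bar k}|^2}{\lambda_j\lambda_k^2},$$
where $C_1$ bounds the curvature of $\chi$. The Cauchy-Schwarz inequality gives $|\partial v|^2\leq vN$, and (i) follows. \hfill $\Box$

\section{Holomorphic discs in pluriclosed manifolds}\label{section:discs}

\subsection{Compactness}

A {\it disc} is a holomorphic map $f$ from the unit disc $\D$ to $X$ whose area $A_\omega(f):=\int_\D f^\star\omega$ is finite. We put $f_r(z):=f(rz)$, and $\oint$ stands for the mean value over the unit circle. For $B>0$, let $\Bc_B$ be the set of holomorphic maps $f:\D\to X$ such that
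$$(1-|z|^2)\,|f'(z)|_\chi\leq B,\qquad z\in\D.$$
It is compact for locally uniform convergence, and the area is lower semicontinuous on it.

Fix a smooth embedding of $X$ in a Euclidean space, of diameter at most $1$, and write $|x-y|$ for the Euclidean distance. A disc has radial boundary values almost everywhere. The Cauchy-Schwarz inequality along the radii gives
\begin{equation}\label{eqn:radial}\oint|f-f_r|^2\leq C_0\,\log\frac{1}{r}\int_{r<|z|<1}f^\star\chi,\qquad 0<r<1.\end{equation}
Consequently, if discs of bounded area converge locally uniformly, their boundary values converge in $L^2$.

\begin{Lem}\label{Lem:Brody} Let $\omega_k\to\omega$ be Hermitian metrics and let $f_k$ be discs such that $\limsup A_{\omega_k}(f_k)<m(\omega)$. Then, for some $B$, all but finitely many $f_k$ lie in $\Bc_B$.
\end{Lem}

\noindent{\it Proof.} Otherwise, Brody's Lemma [Bro78] produces a non-constant map $\C\to X$ of $\omega$-area less than $m(\omega)$. Having finite area, it extends holomorphically to $\Proj^1$ (see [Sik94]), a contradiction. \hfill $\Box$

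\begin{Lem}\label{Lem:centre} Given $B,\delta>0$, there exists $\kappa\in(0,\,1)$ such that, for every disc $f\in\Bc_B$ and every $x\in X$,
$$\oint|f-x|^2+\kappa\,A_\chi(f)\leq(2\pi n+1)\,\kappa\quad\implies\quad|f(0)-x|<\delta.$$
\end{Lem}

\noindent{\it Proof.} Otherwise, letting $\kappa\to 0$, we get in the limit a point $x$ and a disc $f\in\Bc_B$ with boundary values equal to $x$, but with $f(0)\neq x$. Then $f-x\in W^{1,2}_0(\D)$. By Hardy's inequality, $f-x$ is square-integrable for the Poincar\'e area. It is also Lipschitz for the Poincar\'e metric, so $f(z)\to x$ uniformly as $|z|\to 1$. Hence $f$ maps an annulus $\{r<|z|\leq 1\}$ into a chart and is constant on its outer boundary. So $f$ is constant, a contradiction. \hfill $\Box$

\subsection{The second variation of the area}

\begin{Def} A disc $f$ is {\bf regular} if it lies in some $\Bc_B$ and $A_\chi(f)-A_\chi(f_r)=O(1-r)$ as $r\to 1$.
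\end{Def}

This notion does not depend on the metric. All our extremal discs will be regular.

\begin{Prop}\label{Prop:second-variation} Let $\omega$ be a {\bf pluriclosed} metric and let $f$ be a regular disc. Then $f$ is continuous on $\overline\D$, and $f^\star T^{1,\,0}X$ has a continuous frame $e_1,\dots,e_n$ on $\overline\D$ that is holomorphic on $\D$ and $\omega$-orthonormal on $\partial\D$.

For any integers $k_1,\dots,k_n\geq 1$, there are discs $f_{j,\,\xi}$, continuous on $\overline\D$ and depending holomorphically on $\xi\in\C$ near $0$, such that:

\vspace{1ex}

(i)\, $f_{j,\,0}=f$ and $\partial_\xi f_{j,\,\xi}|_{\xi=0}=s_j:=z^{k_j}e_j$;

\vspace{1ex}

(ii)\, $f_{j,\,\xi}(0)=f(0)$ and $f_{j,\,\xi}'(0)=f'(0)+\xi\,s_j'(0)$;

\vspace{1ex}

(iii)\, the areas $A_\omega(f_{j,\,\xi})$ are smooth in $\xi$ and
\begin{equation}\label{eqn:second-variation}\sum_{j=1}^n\partial_\xi\partial_{\bar\xi}A_\omega(f_{j,\,\xi})\Big|_{\xi=0}=2\pi\sum_{j=1}^nk_j-\int_\D f^\star\rho(\omega).\end{equation}
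The same holds after the frame has been changed by a constant unitary matrix.
\end{Prop}

\noindent{\it Proof.} $\bullet$ {\it Coordinates along $f$.} Since $f\in\Bc_B$, it maps Poincar\'e balls of a fixed small radius into charts. The mean value inequality on these balls and the regularity of $f$ give $|f'(z)|^2\leq C/(1-|z|)$. So $f$ is H\"older continuous on $\overline\D$.

By [For07, Theorem 1.2], the graph of a continuous map $\overline\D\to X$ that is holomorphic on $\D$ has a neighbourhood in $\C\times X$ that is fibrewise biholomorphic to an open subset of $\C\times\C^n$. Thus
$$f(z)=\sigma(z,\,\hat f(z)),$$
where $\sigma$ is holomorphic near the graph of $\hat f:\overline\D\to\C^n$ and locally biholomorphic in its second variable. By regularity, the $L^2$-means of $\hat f'$ are bounded on a sequence of circles whose radii tend to $1$. Hence $\hat f'$ lies in the Hardy space $H^2$.

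\vspace{1ex}

$\bullet$ {\it The frame.} On $\partial\D$, the matrix $H$ of $\omega$ in these coordinates is positive definite and of class $W^{1,2}$, hence H\"older continuous. By the classical factorisation theorem (see [CG81]), $H=N^\star N$, where $N$ and $M:=N^{-1}$ are continuous on $\overline\D$ and holomorphic on $\D$.

Let us check that $N'\in H^2$. Denote by a subscript $h$ the precomposition with the rotation of angle $h$. Then
$$M^\star(H_h-H)M_h=\big((N_h-N)M\big)^\star+(N_h-N)M_h.$$
The two terms on the right are $L^2$-orthogonal, because $N_h-N$ vanishes at $0$. Hence $\|N_h-N\|_{L^2}\leq C\|H_h-H\|_{L^2}=O(h)$, so $N'$ and $M'$ lie in $H^2$.

The columns $M_j$ of $M$ define the frame $(e_j)$. We put
$$f_{j,\,\xi}(z):=\sigma\big(z,\,\hat f(z)+\xi\,z^{k_j}M_j(z)\big).$$
Properties (i) and (ii) are immediate. Every $\xi$-derivative of the area density is $O(1+|\hat f'|^2+|M'|^2)$, so we may differentiate the area under the integral sign.

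\vspace{1ex}

$\bullet$ {\it The computation.} Let $\gamma$ be the pullback of $\omega$ under $(z,\,\xi)\mapsto f_{j,\,\xi}(z)$. The equation $\partial\bar\partial\gamma=0$ reads
$$\partial_\xi\partial_{\bar\xi}\gamma_{z\bar z}=\partial_z\partial_{\bar z}\gamma_{\xi\bar\xi}-2\operatorname{Re}\,\partial_{\bar z}\big(\partial_z\gamma_{\xi\bar\xi}-\partial_\xi\gamma_{z\bar\xi}\big).$$
At $\xi=0$, we have $\gamma_{\xi\bar\xi}=|s_j|^2_\omega$, and the last parenthesis equals $T(f',\,s_j,\,\bar s_j)$. By Stokes's Theorem, the left-hand side of (\ref{eqn:second-variation}) is therefore
$$\lim_{r\to 1}\int_{|z|<r}D\eta=\lim_{r\to 1}2\operatorname{Im}\int_{|z|=r}\eta,\qquad\eta:=\sum_j\Big(\frac12\,\partial_z|s_j|^2_\omega-T(f',\,s_j,\,\bar s_j)\Big)\,dz.$$

Let $G$ be the Gram matrix of $s_1,\dots,s_n$ and put $\Gamma:=\frac12\,\partial_zG-\big(T(f',\,s_j,\,\bar s_k)\big)_{j,k}$. Then $\eta=\tr(\Gamma)\,dz$, while
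$$\tilde\eta:=\tr(G^{-1}\Gamma)\,dz=\frac12\,\partial\log\det G-f^\star\tau.$$
As $r\to 1$, the matrix $G$ tends uniformly to the identity on $\{|z|=r\}$ and $\Gamma$ stays bounded in $L^2$. So we may replace $\eta$ by $\tilde\eta$ in the limit. By (\ref{eqn:rho}) and the Poincar\'e-Lelong formula for $s_1\wedge\dots\wedge s_n$,
$$D\tilde\eta=2\pi\Big(\sum_jk_j\Big)\,\delta_0-f^\star\rho(\omega).$$
This proves (\ref{eqn:second-variation}). \hfill $\Box$

\subsection{Discs of small area along the flow}

In the rest of this section and in the next one, $(\omega_t)_{0\leq t<T}$ is the maximal solution of (\ref{eqn:flow}). Seeking a contradiction, we suppose that
\begin{equation}\label{eqn:assumption}2\pi(n+1)\,T<m(\omega_0).\end{equation}

\begin{Prop}\label{Prop:derivative-bound} There exist $a,B>0$ such that, for every $t\in[0,\,T)$, every disc $f$ with $A_{\omega_t}(f)\leq a$ lies in $\Bc_B$.
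\end{Prop}

\noindent{\it Proof.} Choose $a_0$ strictly between the two sides of (\ref{eqn:assumption}) and put
$$a_t:=a_0-2\pi(n+1)\,t,\qquad\Phi(f,\,t):=|f'(0)|_\chi^3\,\big(a_t-A_{\omega_t}(f)\big).$$
By Lemma \ref{Lem:Brody}, $b:=\sup_f\Phi(f,\,0)$ is finite, and it is clearly positive.

\vspace{1ex}

$\bullet$ {\it If $t_1<T$ and $m(\omega_t)>a_t$ on $[0,\,t_1]$, then $\Phi\leq b$ for $t\leq t_1$.}

Suppose not. By Lemma \ref{Lem:Brody}, the pairs $(f,\,t)$ with $t\leq t_1$ and $A_{\omega_t}(f)\leq a_t$ form a compact set, on which $\Phi$ is upper semicontinuous. So $\Phi$ attains a maximum greater than $b$ at some $(f,\,t)$ with $t>0$. The inequality $\Phi(f_r,\,t)\leq\Phi(f,\,t)$ gives
$$A_{\omega_t}(f)-A_{\omega_t}(f_r)\leq(r^{-3}-1)\,a_0,$$
so $f$ is regular.

We apply Proposition \ref{Prop:second-variation} to $f$ and $\omega_t$. After a unitary change of frame, the vectors $e_2(0),\dots,e_n(0)$ are $\chi$-orthogonal to $f'(0)$. Take $k_1=2$ and $k_2=\dots=k_n=1$. Then $|f'_{j,\,\xi}(0)|_\chi\geq|f'(0)|_\chi$ for every $j$, so each function $\xi\mapsto A_{\omega_t}(f_{j,\,\xi})$ has a minimum at $0$. By (\ref{eqn:second-variation}), $\int_\D f^\star\rho(\omega_t)\leq 2\pi(n+1)$. Hence
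$$\partial_t\big(a_t-A_{\omega_t}(f)\big)=-2\pi(n+1)+\int_\D f^\star\rho(\omega_t)-A_\chi(f)<0.$$
So $\Phi(f,\,\cdot)$ is larger at slightly earlier times, a contradiction.

\vspace{1ex}

$\bullet$ {\it We have $m(\omega_t)>a_t$ for all $t<T$.}

The function $m(\omega_t)$ is continuous or identically infinite. If the claim fails, let $t_1$ be the first time at which $m(\omega_{t_1})=a_{t_1}$. By the previous step and continuity in $t$, $\Phi(\cdot,\,t_1)\leq b$. Let $\nu:\Proj^1\to X$ be the normalisation of a rational curve of $\omega_{t_1}$-area $a_{t_1}$, parametrised so as to be immersive at $0$ and $\infty$. For the discs $f(z)=\nu(Rz)$, the first factor of $\Phi(f,\,t_1)$ is of order $R^3$ and the second is of order $R^{-2}$. Letting $R\to+\infty$ gives a contradiction.

\vspace{1ex}

Thus $\Phi\leq b$ on $[0,\,T)$. Put $a:=a_T/2>0$. If $A_{\omega_t}(f)\leq a$, then $|f'(0)|_\chi\leq B:=(b/a)^{1/3}$. We conclude by composing $f$ with the automorphisms of $\D$. \hfill $\Box$

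\section{The lower bound for the metric}\label{section:lower-bound}

We now prove (i) of Theorem \ref{The:flow}.

\subsection{Rescaling}

By Lemma \ref{Lem:Schwarz}, there are points $x_i\to x_\infty$ and times $t_i\to T$ such that
$$\Lambda_i:=v(x_i,\,t_i)=\max_{X\times[0,\,t_i]}v\longrightarrow+\infty.$$
We rescale the metrics and {\it reverse the time}:
$$g_i(s):=\Lambda_i\,\omega_{t_i-s/\Lambda_i},\qquad 0\leq s\leq\Lambda_it_i.$$
From now on, $\Delta$, $v$, $w$ and the area $A_s$ refer to $g_i(s)$, the index $i$ being omitted. With $\square:=\partial_s+\Delta$, we have
\begin{equation}\label{eqn:rescaled}\partial_sg_i=\rho(g_i)-\chi,\qquad w\leq 0,\qquad w(x_i,\,0)=0,\qquad\square w\geq-C_1v\geq-C_1.\end{equation}
In particular, $\chi\leq g_i(s)$. Proposition \ref{Prop:derivative-bound} becomes
\begin{equation}\label{eqn:rescaled-bound}A_s(f)\leq\Lambda_i\,a\quad\implies\quad f\in\Bc_B.\end{equation}

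Fix a chart $\phi$ around $x_\infty$, a compact neighbourhood $V$ of $x_\infty$ and $r_0>0$ such that every element of the compact set $\Bc:=\{f\in\Bc_B\,\mid\,f(0)\in V\}$ maps $\{|z|\leq 2r_0\}$ into a fixed compact part of the chart. We may assume that $x_i\in V$. The map
$$J:\Bc\longrightarrow L^2(\partial\D,\,\C^n),\qquad Jf:=\phi\circ f_{r_0},$$
is continuous and, by analytic continuation, injective. So its inverse is uniformly continuous.

Our maximum principle on the space of discs is the following

\begin{Lem}\label{Lem:max-principle} Fix $i$, an interval $[s_0,\,s_1]\subset[0,\,\Lambda_it_i]$, a point $y\in X$, a constant $\lambda>0$ and a smooth function $U(z,\,x,\,s)$ on $\partial\D\times X\times[s_0,\,s_1]$. Let $\ell$ be either $0$ or, if $y\in V$, a functional $f\mapsto\operatorname{Re}\langle Jf,\,e\rangle+const$ with $e\in L^2$. Then
$$\Phi(f,\,s):=\oint U(z,\,f(z),\,s)+\ell(f)-\lambda\,A_s(f)$$
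attains its maximum on the set of pairs $(f,\,s)$ with $f(0)=y$ and $A_s(f)\leq\Lambda_i\,a$. If a maximum point satisfies $s<s_1$ and $A_s(f)<\Lambda_i\,a$, then
\begin{equation}\label{eqn:max-principle}\oint(\square U)(z,\,f(z),\,s)+\lambda\,\big(A_\chi(f)-2\pi n\big)\leq 0.\end{equation}
\end{Lem}

\noindent{\it Proof.} The set is compact by (\ref{eqn:rescaled-bound}), and $\Phi$ is upper semicontinuous on it by (\ref{eqn:radial}). At a maximum point, put $d_r:=A_s(f)-A_s(f_r)$. From $\Phi(f_r,\,s)\leq\Phi(f,\,s)$ and (\ref{eqn:radial}) we get
$$\lambda\,d_r\leq C\sqrt{(1-r)\,d_r}+C(1-r)$$
for $r$ near $1$. Thus $d_r=O(1-r)$ and $f$ is regular.

Apply Proposition \ref{Prop:second-variation} to $g_i(s)$, with $k_1=\dots=k_n=1$. By maximality,
$$\partial_s\Phi(f,\,s)+\sum_j\partial_\xi\partial_{\bar\xi}\Phi(f_{j,\,\xi},\,s)\Big|_{\xi=0}\leq 0.$$
The first term of $\Phi$ contributes $\oint\square U$, because the sections $ze_j$ are orthonormal on $\partial\D$. The second contributes $0$, because $Jf_{j,\,\xi}$ is holomorphic in $\xi$. In the contribution of the area, the integrals of $\rho(g_i)$ coming from (\ref{eqn:rescaled}) and (\ref{eqn:second-variation}) cancel, leaving $2\pi n-A_\chi(f)$. \hfill $\Box$

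\vspace{2ex}

The term $A_\chi(f)$ in (\ref{eqn:max-principle}) is what we gain from the forcing term in (\ref{eqn:flow}).

\subsection{Two estimates for the heat equation}

Fix $\delta,C_2>0$ such that, for every $x\in X$, there is a smooth function $\psi_x$ near $\{y\,\mid\,|y-x|\leq\delta\}$ with
$$-C_2\leq\psi_x\leq 0\qquad\mbox{and}\qquad i\partial\bar\partial\psi_x\geq(C_1+1)\,\chi.$$
Let $\kappa$ be given by Lemma \ref{Lem:centre} for $B$ and $\delta$.

Let $s_0\geq 0$ and $L>0$ satisfy $s_0+2L\leq\Lambda_it_i$ and $L\leq\Lambda_i\,a$. For $x\in X$, let $u_x(y,\,s)$ be the solution on $X\times[s_0,\,s_0+2L]$ of
\begin{equation}\label{eqn:u}\square u_x=-\frac{|y-x|^2}{L},\qquad u_x(\cdot,\,s_0+2L)=0.\end{equation}
It depends smoothly on $x$, and $0\leq u_x\leq 2$. Informally, $u_x$ measures how far from $x$ the Brownian motion issued from $y$ stays on average.

\begin{Lem}\label{Lem:u} (i)\, If $|y-x|\geq\delta$ and $s\in[s_0,\,s_0+L]$, then $u_x(y,\,s)\geq\kappa$.

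(ii)\, For all $x,y\in X$, we have
$$u_x(y,\,s_0)\geq\kappa\,\bigg(1+\frac{w(y,\,s_0)-C_2}{\log(1+L)}\bigg).$$
\end{Lem}

\noindent{\it Proof.} (i)\, Suppose that $u_x(y,\,s')<\kappa$ for some $s'\leq s_0+L$. We apply Lemma \ref{Lem:max-principle} on $[s',\,s_0+2L]$ to
$$\Phi(f,\,s):=-\oint u_x(f,\,s)-\frac{\kappa}{L}\,(s-s')-\frac{\kappa}{L}\,A_s(f).$$
The constant disc at time $s'$ shows that the maximum exceeds $-\kappa$. So a maximum point satisfies $s-s'<L$ and $A_s(f)<L$. Inequality (\ref{eqn:max-principle}) then reads
$$\oint|f-x|^2+\kappa\,A_\chi(f)\leq(2\pi n+1)\,\kappa.$$
By Lemma \ref{Lem:centre}, $|y-x|=|f(0)-x|<\delta$.

\vspace{1ex}

(ii)\, By (i), we may assume that $|y-x|\leq\delta$. On $\{|y-x|\leq\delta\}\times[s_0,\,s_0+L]$, put
$$W:=w+\psi_x,\qquad Z:=-\log(1+L+s_0-s)+\frac{\log(1+L)}{\kappa}\,u_x.$$
By (\ref{eqn:rescaled}), we have $W\leq 0$ and $\square W\geq v\geq e^W$. Meanwhile, $\square Z\leq(1+L+s_0-s)^{-1}\leq e^Z$. We have $Z\geq 0$ when $s=s_0+L$ and, by (i), also when $|y-x|=\delta$. At a positive maximum of $W-Z$, we would therefore get $0\geq\square(W-Z)\geq e^W-e^Z>0$. Thus $W\leq Z$, and (ii) follows by taking $s=s_0$. \hfill $\Box$

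\subsection{End of proof of (i) of Theorem \ref{The:flow}}

Let ${\cal K}\subset\Bc$ be the set of limits, along subsequences of indices $i$, of discs $f_i$ with $f_i(0)=x_i$ for which there are times $s_i$ and a constant $M$ independent of $i$ such that
\begin{equation}\label{eqn:admissible}s_i\leq M,\qquad A_{s_i}(f_i)\leq M,\qquad\oint w(f_i,\,s_i)\geq-M.\end{equation}
It contains the constant disc $x_\infty$, and $\|J\cdot\|^2$ is bounded on it. We will show that $\|J\cdot\|^2$ can nevertheless be increased by a definite amount near its supremum.

\vspace{1ex}

$\bullet$ {\it Choice of the constants.} Put $\kappa_1:=\kappa/16$ and $\kappa_2:=\kappa_1/(4\pi n)$. Choose $R<1$ such that $2C_0\log(1/R)\leq\kappa_2$. By the uniform continuity of $J^{-1}$, there is $c>0$ such that, for all $f,h\in\Bc$,
\begin{equation}\label{eqn:c}\oint|h_R-f_R|^2\geq\frac{\kappa_1}{8}\quad\implies\quad\|Jh-Jf\|^2\geq c.\end{equation}
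Put $K:=12/c$ and $\eta:=\min(c/2,\,\kappa/(4K))$. Choose $f\in{\cal K}$ such that
\begin{equation}\label{eqn:near-max}\|Jf\|^2>\sup_{h\in{\cal K}}\|Jh\|^2-\eta,\end{equation}
together with $f_i\to f$, $s_i$ and $M$ as in (\ref{eqn:admissible}). Finally, choose $L$ large and then $\varepsilon>0$ small so that
$$\frac{M+C_2}{\log(1+L)}\leq\frac14,\qquad\frac{\kappa_2M}{L}\leq\frac{\kappa}{8},\qquad\varepsilon M\leq\frac{\kappa}{8},\qquad\varepsilon\,C_1L\leq\frac{\kappa_1}{4}.$$
None of these constants depends on $i$, which we now take large.

\vspace{1ex}

$\bullet$ {\it A new element of ${\cal K}$.} Let $u_x$ be defined by (\ref{eqn:u}) with $s_0=s_i$. For discs $h$ centred at $x_i$ and for $s\in[s_i,\,s_i+2L]$, put $\ell_i(h):=\operatorname{Re}\langle Jh-Jf_i,\,Jf_i\rangle$ and
\begin{eqnarray*}\Phi_i(h,\,s)&:=&\oint\Big(u_{f_i(Rz)}(h(z),\,s)+\varepsilon\,w(h(z),\,s)\Big)\\
&+&\frac{\kappa_1}{L}\,(s-s_i)+K\,\ell_i(h)-\frac{\kappa_2}{L}\,A_s(h).\end{eqnarray*}
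Note that
\begin{equation}\label{eqn:Pythagoras}\|Jh\|^2-\|Jf_i\|^2=2\ell_i(h)+\|Jh-Jf_i\|^2.\end{equation}
By (ii) of Lemma \ref{Lem:u} and (\ref{eqn:admissible}),
$$\Phi_i(f_i,\,s_i)\geq\frac{3\kappa}{4}-\frac{\kappa}{8}-\frac{\kappa}{8}=\frac{\kappa}{2}.$$

Let $(h_i,\,\sigma_i)$ be a maximum point of $\Phi_i$, as in Lemma \ref{Lem:max-principle}. Recall that $u_x\leq 2$, that $w\leq 0$, and that $\ell_i$ is bounded on $\Bc$ independently of $i$. The inequality $\Phi_i(h_i,\,\sigma_i)>0$ thus gives
\begin{equation}\label{eqn:ell}\ell_i(h_i)\geq-3/K,\end{equation}
as well as upper bounds independent of $i$ for $A_{\sigma_i}(h_i)$ and $-\oint w(h_i,\,\sigma_i)$. Since $\sigma_i\leq M+2L$, a subsequence of $(h_i)$ converges to an element of ${\cal K}$. By (\ref{eqn:near-max}), for large $i$ in this subsequence,
\begin{equation}\label{eqn:small-gain}\|Jh_i\|^2-\|Jf_i\|^2<\eta.\end{equation}

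\vspace{1ex}

$\bullet$ {\it Conclusion.} By (\ref{eqn:Pythagoras}) and (\ref{eqn:small-gain}), $\ell_i(h_i)<\eta/2$. If $\sigma_i$ were equal to $s_i+2L$, where $u_x$ vanishes, we would have $\Phi_i(h_i,\,\sigma_i)\leq 2\kappa_1+K\eta/2\leq\kappa/4$. This is impossible, so (\ref{eqn:max-principle}) applies. Together with (\ref{eqn:rescaled}) and (\ref{eqn:u}), it gives
$$\oint|h_i-(f_i)_R|^2\geq\kappa_1-\varepsilon\,C_1L+\kappa_2\,\big(A_\chi(h_i)-2\pi n\big)\geq\frac{\kappa_1}{4}+\kappa_2\,A_\chi(h_i).$$
On the other hand, (\ref{eqn:radial}) and the choice of $R$ give
$$\oint|h_i-(f_i)_R|^2\leq\kappa_2\,A_\chi(h_i)+2\oint|(h_i)_R-(f_i)_R|^2.$$
So the last integral is at least $\kappa_1/8$. From (\ref{eqn:c}), (\ref{eqn:Pythagoras}) and (\ref{eqn:ell}), we get
$$\|Jh_i\|^2-\|Jf_i\|^2\geq c-\frac{6}{K}=\frac{c}{2}\geq\eta,$$
contradicting (\ref{eqn:small-gain}). Hence (\ref{eqn:assumption}) is false. \hfill $\Box$

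\section{Rational curves}\label{section:rational-curves}

\subsection{Proofs of the main results}

\begin{Prop}\label{Prop:threshold} Let $\alpha\in\Pc$ be such that $\mu:=\mu(\alpha)$ is finite. Then there is a {\bf rational curve} $C\subset X$ with $(\alpha+\mu K_X)\cdot C=0$ and $0<-K_X\cdot C\leq n+1$.
\end{Prop}

\noindent{\it Proof.} Let $\omega_0\in\alpha$ be a metric and run (\ref{eqn:flow}) with $\chi=\varepsilon\,\omega_0$. By (i) of Theorem \ref{The:flow}, the class $(1+\varepsilon t)\,\alpha+2\pi t\,K_X$ lies in $\Pc$ whenever $2\pi(n+1)\,t<m(\omega_0)$. Letting $\varepsilon\to 0$, we get $m(\omega_0)\leq(n+1)\,\mu$. So some rational curve $C$ satisfies $\alpha\cdot C\leq(n+1)\,\mu(\alpha)$.

Now put $\beta:=\alpha+\mu K_X\in\overline{\Pc}$. For $\varepsilon>0$, we have $\beta+\varepsilon\alpha\in\Pc$ and $\mu(\beta+\varepsilon\alpha)=\varepsilon\mu$. By what precedes, there is a rational curve $C_\varepsilon$ such that
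$$\beta\cdot C_\varepsilon+\varepsilon\,\alpha\cdot C_\varepsilon\leq(n+1)\,\varepsilon\mu.$$
Hence $\alpha\cdot C_\varepsilon\leq(n+1)\,\mu$ and $\beta\cdot C_\varepsilon\to 0$ as $\varepsilon\to 0$. By Lemma \ref{Lem:cones}, the curves $C_\varepsilon$ have finitely many classes, so $\beta\cdot C_\varepsilon=0$ for small $\varepsilon$. Then $-K_X\cdot C_\varepsilon=\alpha\cdot C_\varepsilon/\mu\in(0,\,n+1]$. \hfill $\Box$

\vspace{2ex}

\noindent$\bullet$ {\bf Proof of Theorem \ref{The:cone}.} Choose one curve $C_j$ in each class of rational curves with $0<-K_X\cdot C\leq n+1$. If $\alpha\in\Pc$ and $(K_X+\alpha)\cdot C_j<0$, then $\alpha\cdot C_j<n+1$. So the countability and finiteness claims follow from Lemma \ref{Lem:cones}. Part (ii) follows from Proposition \ref{Prop:threshold}, as the classes in $\Pc$ are positive on curves.

Let ${\cal N}'$ be the cone on the right-hand side of (i). It is closed, because the rays $\R_{\geq 0}[C_j]$ accumulate only in $\{K_X\geq 0\}$. Suppose that ${\cal N}'\neq\Nc$. Some Aeppli class is then non-negative on ${\cal N}'$ and negative somewhere on $\Nc$. Adding a suitable element of $\Pc$ to it, we get a class $\beta\in\partial\Pc$ that is positive on ${\cal N}'\setminus\{0\}$. In particular, $K_X<0$ on the non-zero elements of $\Nc\cap\{\beta=0\}$. By (i) of Lemma \ref{Lem:cones}, $\alpha:=\beta-\varepsilon K_X$ lies in $\Pc$ for small $\varepsilon>0$, and $\mu(\alpha)=\varepsilon$. Proposition \ref{Prop:threshold} gives $\beta\cdot C_j=0$ for some $j$, a contradiction. \hfill $\Box$

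\vspace{2ex}

Corollary \ref{Cor:Mori} follows, since $\mu(\alpha)=+\infty$ when there are no rational curves.

\vspace{2ex}

\noindent$\bullet$ {\bf Proof of (ii) and (iii) of Theorem \ref{The:flow}.} The class in (ii) is $[\omega_t]_A$, so $T$ is at most the stated supremum. Suppose that $T<+\infty$. Applying (i) from time $t$ on, we get
$$m(\omega_t)\leq 2\pi(n+1)\,(T-t).$$
Put $\alpha:=[\omega_0]_A+T\,[\chi]_A\in\Pc$. If $\alpha+2\pi T\,K_X$ were in $\Pc$, then $[\omega_t]_A-\varepsilon\,[\omega_0]_A$ would be in $\Pc$ for some $\varepsilon>0$ and all $t$ near $T$. We would get $m(\omega_t)\geq\varepsilon\,m(\omega_0)>0$, which is impossible. Thus $\mu(\alpha)=2\pi T$. This proves (ii), and (iii) follows from Proposition \ref{Prop:threshold}. \hfill $\Box$

\subsection{Balanced hyperbolicity is not enough}\label{subsection:example}

Recall that $X$ is {\it balanced hyperbolic} if it has a metric $\omega$ such that $d\omega^{n-1}=0$ and the lift of $\omega^{n-1}$ to the universal cover has a bounded primitive.

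We start from a classical threefold of Blanchard's [Bla56]. Pull back the twistor fibration over $\Proj^1$ of a flat hyperk\"ahler $4$-torus by a double cover $E\to\Proj^1$, where $E$ is an elliptic curve. The resulting threefold $Z$ is diffeomorphic to a $6$-torus, and its product metric $\omega_Z$ is balanced. It has no rational curves, as it is fibred in tori over $E$. The horizontal copies of $E$ have as normal bundle the pullback of ${\cal O}(1)^{\oplus 2}$, so $K_Z\cdot E=-4$.

Let $Y$ be a product of two curves of genus $\geq 2$, with the product $\omega_Y$ of their Poincar\'e metrics. On $X:=Z\times Y$, we have
$$(\omega_Z+\omega_Y)^4=\omega_Y\wedge(4\,\omega_Z^3+6\,\omega_Z^2\wedge\omega_Y).$$
The second factor is $d$-closed, while the lift of $\omega_Y$ has a bounded primitive. So $X$ is {\bf balanced hyperbolic}. It has no rational curves, yet $K_X\cdot E<0$.

\section{Appendix}\label{section:appendix}

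\noindent{\it Proof of (ii) of Lemma \ref{Lem:Schwarz}.} We follow [JS20] and keep track of the forcing term. Suppose that $T<+\infty$ and that $v$ is bounded.

With a metric $\omega$ and a $(2,\,0)$-form $\beta$ such that $\partial\omega=\bar\partial\beta$, Jordan and Streets associate the Hermitian metric of determinant $1$
$$G(\omega,\,\beta)=\begin{pmatrix}g_{j\bar k}+\beta_{jp}\bar\beta_{\bar k\bar q}\,g^{p\bar q}&\beta_{jp}\,g^{p\bar m}\\ \bar\beta_{\bar k\bar q}\,g^{l\bar q}&g^{l\bar m}\end{pmatrix}$$
on $T^{1,\,0}X\oplus\Lambda^{1,\,0}X$. By [JS20, Proposition 3.2], its derivative in the direction of the pluriclosed flow is $-S(G)$, where $S(G)$ is the $\omega$-trace of the Chern curvature of $G$.

Cover $X$ by finitely many small coordinate balls and write $\partial\omega_0=\bar\partial\beta_0$ and $\partial\chi=\bar\partial b$ near the closure of each one. By (\ref{eqn:rho}), the form $\beta_t:=\beta_0+t\,b-i\int_0^t\partial\tau$ satisfies $\partial\omega_t=\bar\partial\beta_t$. Put
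$$G:=G(\omega_t,\,\beta_t),\qquad\widehat G:=G(\omega_0,\,\beta_0+t\,b),$$
and let $\Upsilon$ be the difference of their Chern connections. When we pass from one ball to another, $G$ and $\widehat G$ change by the same holomorphic bundle automorphism. So $P:=\tr_G\widehat G$ and $|\Upsilon|^2$ are globally defined.

We have $\partial_tG=-S(G)+F$, where $F$ is the derivative of $G(\cdot,\,\cdot)$ in the direction $(\chi,\,b)$. It is a smooth function of the point and of $G$, and $|F|_G\leq C\,(|\chi|_{\omega_t}+|b|_{\omega_t})$ is bounded because $v$ is. The computation of [JS20, Lemma 3.5] therefore gives
$$(\partial_t-\Delta)P\leq-|\Upsilon|^2_{\omega_t^{-1},\,G^{-1},\,\widehat G}+C\,P.$$
Hence $P$ is bounded. Since both determinants equal $1$, the metrics $G$ and $\widehat G$ are uniformly equivalent, and so are $\omega_t$ and $\omega_0$.

In the evolution of $\Upsilon$, the forcing adds the term $\nabla(G^{-1}F)=O(1+|\Upsilon|)$. It also adds bounded terms to the time derivatives of the metrics that define $|\Upsilon|^2$. The torsion of $\omega_t$ is $O(1+|\Upsilon|)$ too. So [JS20, Proposition 3.3] yields
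$$(\partial_t-\Delta)|\Upsilon|^2\leq C\,(1+|\Upsilon|^2).$$
The maximum principle for $|\Upsilon|^2+C'P$, with $C'$ large, bounds $\omega_t$ in $C^1$. In view of (\ref{eqn:rho-coordinates}), the parabolic $L^p$ and Schauder estimates then bound all its derivatives. The flow thus extends beyond $T$, a contradiction. \hfill $\Box$

\vspace{3ex}

\noindent{\bf References.}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

[Bla56] A. Blanchard --- {\it Sur les vari\'et\'es analytiques complexes} --- Ann. Sci. \'Ecole Norm. Sup. {\bf 73} (1956), 157-202.

[BM14] D. Barlet, J. Magn\'usson --- {\it Cycles analytiques complexes I} --- Cours Sp\'ecialis\'es {\bf 22}, Soc. Math. France, 2014.

[Bro78] R. Brody --- {\it Compact Manifolds and Hyperbolicity} --- Trans. Amer. Math. Soc. {\bf 235} (1978), 213-219.

[CG81] K. Clancey, I. Gohberg --- {\it Factorization of Matrix Functions and Singular Integral Operators} --- Birkh\"auser, 1981.

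[CH20] J. Cao, A. H\"oring --- {\it Rational Curves on Compact K\"ahler Manifolds} --- J. Differential Geom. {\bf 114} (2020), 1-39.

[For07] F. Forstneri\v{c} --- {\it Manifolds of Holomorphic Mappings from Strongly Pseudoconvex Domains} --- Asian J. Math. {\bf 11} (2007), 113-126.

[FSV26] E. Fusi, J. Stanfield, L. Vezzoni --- {\it Long-Time Existence of the Pluriclosed Flow on Some Fibrations} --- arXiv:2606.23540.

[GJS23] M. Garcia-Fernandez, J. Jordan, J. Streets --- {\it Non-K\"ahler Calabi-Yau Geometry and Pluriclosed Flow} --- J. Math. Pures Appl. {\bf 177} (2023), 329-367.

[HaP24] C. Hacon, M. P\u{a}un --- {\it On the Canonical Bundle Formula and Adjunction for Generalized Kaehler Pairs} --- arXiv:2404.12007.

[HL83] R. Harvey, H. B. Lawson --- {\it An Intrinsic Characterization of K\"ahler Manifolds} --- Invent. Math. {\bf 74} (1983), 169-198.

[HoP16] A. H\"oring, T. Peternell --- {\it Minimal Models for K\"ahler Threefolds} --- Invent. Math. {\bf 203} (2016), 217-264.

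[Iwa26] M. Iwai --- {\it An Exposition of Kobayashi's Canonical Ampleness Conjecture} --- arXiv:2611.35597.

[JS20] J. Jordan, J. Streets --- {\it On a Calabi-Type Estimate for Pluriclosed Flow} --- Adv. Math. {\bf 366} (2020); arXiv:1909.00808.

[LSWZ26] Y. Li, H. Sun, Z. Wang, X. Zhou --- {\it Disc Functionals and Rational Curves} --- arXiv:2611.30833.

[Mor82] S. Mori --- {\it Threefolds Whose Canonical Bundles Are Not Numerically Effective} --- Ann. of Math. {\bf 116} (1982), 133-176.

[MP21a] S. Marouani, D. Popovici --- {\it Balanced Hyperbolic and Divisorially Hyperbolic Compact Complex Manifolds} --- arXiv:2107.08972.

[MP21b] S. Marouani, D. Popovici --- {\it Some Properties of Balanced Hyperbolic Compact Complex Manifolds} --- arXiv e-print, July 2021.

[OAI26] OpenAI --- {\it Canonical Ampleness of Compact Hyperbolic K\"ahler Manifolds} --- preprint, September 2026, github.com/openai/math.

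[Ou25] W. Ou --- {\it A Characterization of Uniruled Compact K\"ahler Manifolds} --- arXiv:2501.18088.

[QT26] X. Qin, Y. Tian --- {\it Hyperbolicity, Canonical Ampleness, and Compact Complex Spaces of General Type} --- arXiv:2611.41453.

[Sch07] M. Schweitzer --- {\it Autour de la cohomologie de Bott-Chern} --- arXiv:0709.3528.

[Sik94] J.-C. Sikorav --- {\it Some Properties of Holomorphic Curves in Almost Complex Manifolds} --- Progr. Math. {\bf 117}, Birkh\"auser, 1994, 165-189.

[ST10] J. Streets, G. Tian --- {\it A Parabolic Flow of Pluriclosed Metrics} --- Int. Math. Res. Not. (2010), 3101-3133.

[ST13] J. Streets, G. Tian --- {\it Regularity Results for Pluriclosed Flow} --- Geom. Topol. {\bf 17} (2013), 2389-2429.

[Str16] J. Streets --- {\it Pluriclosed Flow, Born-Infeld Geometry, and Rigidity Results for Generalized K\"ahler Manifolds} --- Comm. Partial Differential Equations {\bf 41} (2016), 318-374.

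[Str26] J. Streets --- {\it Pluriclosed Flow on K\"ahler Manifolds} --- arXiv:2611.11614.

[TZ06] G. Tian, Z. Zhang --- {\it On the K\"ahler-Ricci Flow on Projective Manifolds of General Type} --- Chinese Ann. Math. Ser. B {\bf 27} (2006), 179-192.

[Ver14] M. Verbitsky --- {\it Rational Curves and Special Metrics on Twistor Spaces} --- Geom. Topol. {\bf 18} (2014), 897-909.

}

\end{document}
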